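# Langlands parameters for spherical varieties and generalised Whittaker models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split reductive group over a $p$-adic field, and let $X$ be a smooth quasi-affine spherical $G$-variety with an eigenmeasure. We prove that the Fargues–Scholze parameter of every irreducible representation occurring in functions on $X$ factors through the image of the dual group of $X$ times its Arthur $\mathrm{SL}_2$. There is no hypothesis on the generic stabiliser, no wavefront hypothesis and no restriction on $p$. As a consequence, the local expectation of relative Langlands duality holds, at the level of semisimple parameters, for polarised hyperspherical varieties, and in particular for spherical generalised Whittaker models.

## 1. Introduction

A basic problem of the relative Langlands program is to decide which representations of a $p$-adic group occur in the functions on a spherical variety. The expected answer is that they are functorial lifts from a smaller group. This paper proves the resulting constraint on semisimple Langlands parameters.

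### 1.1. The expectation of [SV] and [BZSV]

A spherical $G$-variety $X$ determines a connected reductive subgroup $\check G_X\subset\check G$, the image of its dual group, and a commuting homomorphism $\iota:\mathrm{SL}_2\to\check G$ [SV, KS]. Sakellaridis and Venkatesh conjecture that $L^2(X)$ is supported on Arthur parameters which factor through these data.

Ben-Zvi, Sakellaridis and Venkatesh [BZSV] extend this to hyperspherical varieties. They restate the condition as the existence of a fixed point on the dual variety. Gan and Wang [GW, §4] formulate the version for smooth representations, and verify it by theta correspondence for hook-type generalised Whittaker models and several exceptional ones.

### 1.2. The results of this paper

Let $F$ be a finite extension of $\mathbb Q_p$ and $G$ a split connected reductive group over $F$. Write $\varphi_\pi:W_F\to\check G(\overline{\mathbb Q}_\ell)$ for the semisimple parameter attached to an irreducible representation $\pi$ in [FS].

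**Theorem 1.1.** *Let $X$ be a smooth quasi-affine spherical $G$-variety with a $G$-eigen volume form. Normalise the action on functions by the square root of the eigencharacter. If $\pi$ is an irreducible subquotient of $C^\infty(X(F))$, then up to conjugacy*
$$\varphi_\pi(w)=\phi(w)\,\iota\begin{pmatrix}|w|^{1/2}&\\&|w|^{-1/2}\end{pmatrix}\tag{1.1}$$
*for a homomorphism $\phi:W_F\to\check G_X$. The same holds for every $\pi$ in the support of $L^2(X(F))$. If $\varphi_\pi$ is not of this form, then $\mathrm{Ext}^i_{G(F)}(C_c^\infty(X(F)),\pi)=0$ for all $i$.*

The assumptions on $X$ are the customary ones. Any homogeneous spherical variety satisfies them after passing to a torus bundle and adjoining that torus to $G$. Since non-reductive stabilisers are allowed, we also obtain the twisted case.

**Theorem 1.2.** *The conclusion (1.1) holds for the quantization of every polarised hyperspherical variety with an eigenmeasure. It also holds for every generalised Whittaker representation $\mathrm{ind}_{HU^+}^G\chi_\gamma$ with $H$ reductive and $HU^+$ spherical.*

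The precise statement is Theorem 9.1. It covers models for which [GW] states only an expectation, as well as models for $F_4,E_6,E_7,E_8$.

These results do not settle the full conjecture of [SV]. We say nothing about monodromy operators, the boundedness of $\phi$, or its lifting from $\check G_X$ to the isogenous dual group of [SV]. Quantizations involving a non-polarisable Weil representation are not treated.

### 1.3. Earlier work and the method

For unramified representations the constraint is due to Sakellaridis [Sa]. Theta correspondence gives it in many families [GG, GW]. Takaya and Lin [TL] introduced period sheaves on the Fargues–Fontaine curve. For parameters of Langlands–Shahidi type, they derive a constraint of this kind from categorical conjectures. Our results are unconditional.

For affine $X$, [BZSV] define a *Plancherel algebra* by composing morphisms between Hecke translates of a basic sheaf on the loop space. It acts on the period sheaf through cohomological correspondences [LW]. For non-affine $X$, the correspondences we need run from the $!$-period sheaf to the $*$-period sheaf, and cannot be composed.

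We multiply them by letting their legs collide. The obstruction to doing so vanishes for reasons of Frobenius weight. This suffices, because on the trivial bundle the map between the two period sheaves is the injection $C_c^\infty(X(F))\to C^\infty(X(F))$.

The resulting algebra has a unique closed $\check G$-orbit, and we prove that its stabiliser is $\check G_X$. Here we take the ideas of fusion and degeneration from Gaitsgory and Nadler [GN], who left the Weyl group of their dual group conjectural. The induction in Proposition 4.2 follows the pattern of Mars and Springer [MS].

### 1.4. Organisation of the paper

Sections 2 and 3 contain preliminaries. Section 4 constructs cohomology classes on the Grassmannian of the stabiliser, and Section 5 multiplies them. Sections 6 and 7 determine the closed orbit. Section 8 proves Theorem 1.1, and Section 9 treats generalised Whittaker models.

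### 1.5. Notation and conventions

Fix $\ell\ne p$, a square root of the residue cardinality $q$, an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$, and a geometric Frobenius $\mathrm{Fr}\in W_F$. Let $C$ be the completion of $\overline F$.

Sheaves are $\ell$-adically complete étale sheaves [Sc] over the ring of integers $\Lambda$ of a sufficiently large finite extension of $\mathbb Q_\ell$. Cohomology and Ext groups are tensored with $\overline{\mathbb Q}_\ell$ unless we say otherwise. For diamonds, "smooth" means cohomologically smooth.

Other conventions for Hecke operators change our formulas by a Chevalley involution or by inverting $|w|$. Neither change affects (1.1).

## 2. Spherical varieties and their dual groups

Until §8.3, $X=G/J$ is homogeneous, quasi-affine and spherical, with $J$ connected. It has a base point $x_0$ and a volume form with eigencharacter $\eta$.

### 2.1. Local structure

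Choose opposite Borel subgroups $B=TN$ and $B^-=TN^-$ over $F$ with $B^-x_0$ open. Let $\Xi^+$ be the monoid of $\chi$ for which there is a regular function $f_\chi$ with
$$f_\chi(bx)=\chi(b)f_\chi(x)\quad(b\in B^-),\qquad f_\chi(x_0)=1 .$$
These $\chi$ are dominant. Let $\Xi$ be the lattice they generate, $A_X$ the torus with character group $\Xi$, and $\Xi^\perp\subset X_*(T)$ the annihilator of $\Xi$.

Let $L$ be the Levi subgroup whose coroots are those in $\Xi^\perp$. Put $P^-=LU^-\supset B^-$ and $h=2\rho_L$.

Fix $\chi_0$ in the interior of $\Xi^+$. After conjugating $T$, the local structure theorem [Kn, §§2–3] gives
$$\{f_{\chi_0}\neq0\}=P^-x_0\cong U^-\times A_X .$$
The $U^-$-coordinate is a polynomial in the ratios $Df_{\chi_0}/f_{\chi_0}$, for $D\in\mathfrak g$. Let $L_0\subset J$ be the identity component of $\ker(L\to A_X)$. Its maximal torus $T_0\subset T$ has cocharacter group $\Xi^\perp$. The determinant of $T_0$ on the tangent space at $x_0$ shows that
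$$2\rho-h\equiv\pm\eta\pmod{\Xi_{\mathbb Q}},\tag{2.1}$$
with a sign independent of $X$.

### 2.2. The dual group

Let $\Sigma$ be the set of spherical roots, normalised to be positive and primitive in the root lattice. The cone
$$\mathcal C=\{\theta\in\mathrm{Hom}(\Xi,\mathbb Q):\langle\sigma,\theta\rangle\ge0\text{ for all }\sigma\in\Sigma\}$$
is the valuation cone up to sign. It is a fundamental domain for the little Weyl group $W_X$.

Each $\sigma\in\Sigma$ is either a root, or a sum $\alpha+\beta$ of two specified strongly orthogonal roots [SV, §3.1], [KS]. In the second case the support has type $D_n$ ($n\geq2$) or $B_3$. Moreover $\alpha^\vee-\beta^\vee\in\Xi^\perp$, both roots are orthogonal to $h$, and their span contains only the roots $\pm\alpha,\pm\beta$.

Let $\check T_X\subset\check T$ be the torus with rational cocharacter space $\Xi_{\mathbb Q}$. Its centraliser is $\check L$. The group $\check G_X$ is generated by $\check T_X$ and, for each $\sigma$, by

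- the subgroup of type $A_1$ with root $\sigma^\vee$, if $\sigma$ is a root;
- a diagonal $A_1$ with coroot $\sigma$ in the $A_1\times A_1$ of $\alpha^\vee,\beta^\vee$, otherwise.

By [KS], the roots of $\check G$ occurring here are linearly independent. Hence all choices of diagonals give $\check T$-conjugate groups. The map $\iota$ is a principal $\mathrm{SL}_2$ of $\check L$ commuting with $\check G_X$, with diagonal cocharacter $h$.

### 2.3. Boundary degenerations

For $\sigma\in\Sigma$ there is a smooth quasi-affine family of homogeneous $G$-varieties over $\mathbb A^1$, with general fibre $X$ and special fibre $X_\sigma$ [SV, §§2.4–2.5, 4.2]. The functions $f_\chi$ and the chart $U^-\times A_X$ extend over the family. The variety $X_\sigma$ has the same $\Xi$ and $L$, an eigen volume form, and the single spherical root $\sigma$.

The torus $(\ker\sigma)^\circ\subset A_X$ acts on $X_\sigma$ by $G$-automorphisms. After adjoining this torus to $G$, we have
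$$\Sigma=\{\sigma\},\qquad \Xi^\perp_{\mathbb Q}+X_*(Z(G))_{\mathbb Q}=\sigma^\perp.\tag{2.2}$$

**Lemma 2.1.** *Assume (2.2), and put $\alpha=\sigma$ if $\sigma$ is a root. There is a strictly $L$-dominant $\mu_0\in\Xi^\perp$ whose centraliser $M$ has roots $\pm\alpha$, respectively $\pm\alpha,\pm\beta$. The identity component of $J\cap\mathrm{SL}_2(\alpha)$ is a torus, possibly trivial.*

*Proof.* Identify $h$ with a coweight by an invariant form. Modulo the centre, take $\mu_0$ to be a multiple of a generic nearby point of $\alpha^\perp$, respectively $\alpha^\perp\cap\beta^\perp$.

Modulo $Z(G)$, the variety has rank one, so it is parabolically induced from a member of Akhiezer's list [Ak]. If $\sigma$ is a root, the stabilisers in that list have full rank. Then $J\cap M$ has both rank and dimension $\dim T_0+1$, so its identity component is a torus. Otherwise the stabiliser in the list is reductive, of type $B_{n-1}$ or $G_2$, and so is $J\cap M$.

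In both cases the normal subgroup $J\cap\mathrm{SL}_2(\alpha)$ is reductive. It does not contain $\alpha^\vee(\mathbb G_m)$, since $\langle\sigma,\alpha^\vee\rangle\ne0$. ∎

## 3. The affine Grassmannian

Let $\mathrm{Gr}=LG/L^+G$ be the $B_{\mathrm{dR}}$-Grassmannian. It is defined over $\mathrm{Div}^1$. We usually pull it back along the $W_F$-torsor $\mathrm{Spd}\,C\to\mathrm{Div}^1$. Put $\mathcal O=B^+_{\mathrm{dR}}(C)\supset\overline F$, with uniformiser $t$. We use the following facts from [FS, Chapter VI].

**(S1)** Each $V\in\mathrm{Rep}\,\check G$ has a Satake sheaf $\mathcal S_V$, normalised to have weight zero. One has $H^*(\mathrm{Gr},\mathcal S_V)=V$, graded by $2\rho$, and $w\in W_F$ acts by $2\rho(|w|^{-1/2})$.

The derived categories of universally locally acyclic sheaves on the Hecke stacks over $\mathrm{Spd}\,C$, $\mathrm{Spd}\,O_C$ and the residue field are equivalent [FS, VI.6.7]. Thus $\mathcal S_V$ corresponds to an intersection complex on the Witt vector Grassmannian. In particular its stalks in degree $i$ have weights $\le i$.

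**(S2)** Put $Y_\mu=LN^-t^\mu$. The union $\overline Y_\mu=\bigcup_{\nu\ge\mu}Y_\nu$ is closed. The cohomology of $\mathcal S_V$ with supports in $Y_\mu$ is the weight space $V_\mu$, in degree $\langle2\rho,\mu\rangle$.

For a dominant $\chi$, let $Y^c$ be the union of the $Y_\mu$ with $\langle\chi,\mu\rangle=c$. Then $Y^{\ge c}$ is closed, and the cohomology with supports in $Y^c$ is the $\chi$-weight space $V(c)$.

**(S3)** In the fusion and convolution families with two legs, these cohomology groups form local systems. The tensor structure is given by the Künneth formula off the diagonal.

Write points of the convolution space as pairs $(g_1,g_2)\in\mathrm{Gr}^2$, with convolution map $g_2$. It follows that the cohomology of $\mathcal S_V\tilde\boxtimes\mathcal S_{V'}$ with supports in $\{g_1\in Y^{\ge c},\ g_2\in Y^0\}$ is
$$F^c=\bigoplus_{c'\ge c}V(c')\otimes V'(-c').$$

Over $\mathbb C$ the next lemma is due to Ginzburg [Gi].

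**Lemma 3.1.** *There is a principal nilpotent $e\in\check{\mathfrak g}$, of weight $2$ for $2\rho$, whose action on each $V$ is induced by a morphism $\mathcal S_V\to\mathcal S_V[2]$.*

*Proof.* On the Witt vector Grassmannian, take the Chern class of the determinant bundle of a faithful representation. This bundle is equivariant and ample [BS]. Transport the resulting morphisms by (S1).

They are natural in $V$. Since determinants are multiplicative in chains of lattices, they satisfy the Leibniz rule for convolution. By (S3) they define a derivation of the fibre functor, that is, an element $e$ of weight $2$. Hard Lefschetz for $V=\check{\mathfrak g}$ shows that $e$ is principal. ∎

We write $e_L$ for the component of $e$ in $\check{\mathfrak l}$.

## 4. The Grassmannian of the stabiliser

### 4.1. Orbits in the loop space

For $x\in LX(C)$, let $d_\chi(x)$ be the largest pole order at $x$ of a function in the $G$-module generated by $f_\chi$. We say that $x$ is *in the chart* if $f_\chi$ itself attains this order for every $\chi\in\Xi^+$. Let $I\subset L^+G$ be an Iwahori subgroup.

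**Lemma 4.1.** *The function $\chi\mapsto d_\chi(x)$ is a lattice point $\theta$ of $\mathcal C$, called the type of $x$, and all lattice points occur. The points of type $\theta$ in the chart form $L^+P^-\cdot t^{-\theta}x_0$. The points of type $\theta$ form one locally closed $L^+G$-orbit, which is a finite union of locally closed $I$-orbits.*

*Proof.* If $k\in G(\mathcal O)$ has generic reduction, then $kx$ is in the chart. So the type is the invariant valuation attached to $x$, and the first assertion is that of Luna and Vust [LV].

In the chart the ratios $Df_{\chi_0}/f_{\chi_0}$ are integral, hence so is the $U^-$-coordinate. This gives the second assertion and transitivity. Pole orders are semicontinuous, and the same argument works locally on a perfectoid base.

The closure in $G_{\mathcal O}$ of the stabiliser of $t^{-\theta}x_0$ is flat, hence smooth, as the residue characteristic of $\mathcal O$ is zero. By what we have just shown, its special fibre has an open orbit on the flag variety. It therefore has finitely many orbits there. ∎

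Put
$$Z_\theta=\{g\in\mathrm{Gr}: d_\chi(g^{-1}x_0)\le\langle\chi,\theta\rangle\ \text{for all }\chi\},\qquad \mathrm{Gr}_J=\{g: g^{-1}x_0\in L^+X\}.$$
Then $Z_\theta$ is closed, and $\mathrm{Gr}_J$ is the locus of type $0$, which is open in $Z_0$.

For $n\in LN^-$, the function $f_\chi$ has a pole of order $\langle\chi,\mu\rangle$ at $t^{-\mu}n^{-1}x_0$. Lemma 4.1 therefore gives:

> **(4.1)** If $Y_\mu\cap Z_\theta\ne\emptyset$, then $\langle\chi,\mu\rangle\le\langle\chi,\theta\rangle$ for all $\chi\in\Xi^+$. If equality holds for one interior $\chi$, then $\mu|_\Xi=\theta$ and $Y_\mu\cap Z_\theta\subset\mathrm{Gr}_L$.

### 4.2. Weights

A complex with an action of a power of $\mathrm{Fr}$ has *weights $\le0$* if each $H^i$ has weights $\le i$.

Fix a word $s_1\cdots s_r$ in the simple affine reflections. Its *gallery space* consists of the sequences $y_0,\dots,y_r\in LG/I$ in which $y_0$ is the base point and $y_i\neq y_{i-1}$ lies on the $s_i$-line through $y_{i-1}$. We also allow translations by elements of length zero. A *piece* is a locus on which each $y_i^{-1}x_0$ lies in a prescribed $I$-orbit.

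**Proposition 4.2.** *A gallery space has a finite filtration by open subsets whose successive differences are pieces. Each piece is smooth, and its compactly supported cohomology is perfect with weights $\le0$.*

*Proof.* Let $\mathbb P$ be one of the lines. Its stabiliser in $LJ$ consists of the integral points of the closure of $J$ in a parahoric group scheme. This closure is smooth, and acts on $\mathbb P$ algebraically through its special fibre.

By Lemma 4.1 there are countably many orbits on $\mathbb P(C)$, hence finitely many. Each is $\mathbb P^1$, $\mathbb A^1$, $\mathbb G_m$ or finite. On a piece, forgetting $y_r$ is a v-locally trivial fibration whose fibre is such an orbit with at most one point removed. This proves finiteness and smoothness. Ordering $I$-orbits by pole order and then by dimension, and galleries lexicographically, gives the filtration.

Consider complexes $\mathcal M$ on $[I\backslash LX]$ which are equivariant for a power of $\mathrm{Fr}$. Call $\mathcal M$ *good* if each stalk is perfect, and has weights $\le0$ for every lift of a power of $\mathrm{Fr}$ fixing the point. Constant sheaves are good. Restriction to an orbit followed by extension by zero preserves goodness. By descending induction along the gallery, it suffices to prove that
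$$y\mapsto R\Gamma_c(\mathbb P\smallsetminus y,\mathcal M)$$
is good, where $\mathbb P$ is the $s$-line through $y$.

This complex is the fibre of $R\Gamma(\mathbb P,\mathcal M)\to\mathcal M_y$. So we need only bound the weights of $H_c^*(\Omega,\mathcal F)$, where $\Omega$ is a component of an orbit in $\mathbb P$ and $\mathcal F$ is a cohomology sheaf of $\mathcal M$. By equivariance, $\mathcal F|_\Omega$ is a sum of constant and Kummer local systems. Hence
$$H^a_c(\Omega,\mathcal F)=H_c^a(\Omega)\otimes H^0(\Omega,\mathcal F).$$
The first factor has weights $\le a$, and the second embeds in a stalk. A power of the given Frobenius lift preserves $\Omega$. We can make it fix a point of $\Omega$ by composing with an element of the identity component of the stabiliser, which acts trivially on cohomology. This gives the bound. ∎

Let $V,V'$ be irreducible and put $\mathcal S=\mathcal S_V\tilde\boxtimes\mathcal S_{V'}$. Set
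$$Z=\{(g_1,g_2)\in\operatorname{supp}\mathcal S:\ g_1\in Z_\theta,\ g_2\in\mathrm{Gr}_J\}.\tag{4.2}$$

**Corollary 4.3.** *The complex $R\Gamma_c(Z,\mathcal S)$ is perfect with weights $\le0$. Let $\mathcal U\subset Z$ be a nonempty connected smooth open subset lying in the open stratum of $\operatorname{supp}\mathcal S$. Then $H_c^{\mathrm{top}}(\mathcal U,\mathcal S)$ injects into $H_c^*(Z,\mathcal S)$.*

*Proof.* Twisted products of Iwahori cells are gallery spaces. So $Z$ is filtered by pieces on which $\mathcal S$ has constant cohomology, and the first assertion follows from (S1).

Let $Z_1$ be the first piece meeting $\mathcal U$. Let $Z'\subset Z$ be the closed set obtained by deleting the earlier pieces. Then $Z_1\cap\mathcal U$ is open in both $Z_1$ and $\mathcal U$. The class of one of its points generates $H_c^{\mathrm{top}}(\mathcal U,\mathcal S)$ and is nonzero in $H^{\mathrm{top}}_c(Z_1,\mathcal S)$.

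The latter group has weight equal to its degree $n$, whereas $H_c^{n-1}(Z'\smallsetminus Z_1,\mathcal S)$ has weights $<n$. So the class survives in $H_c^n(Z',\mathcal S)$, and hence in $H_c^n(Z,\mathcal S)$. ∎

Taking the first factor trivial shows that $R\Gamma_c(\mathrm{Gr}_J,\mathcal S_V)$ is perfect with weights $\le0$.

### 4.3. Leading terms

Take $\chi$ interior. By (4.1), $Y^{\ge0}\cap\mathrm{Gr}_J=\mathrm{Gr}_{L_0}$, which is ind-proper and lies in $Y^0$. Restricting classes with supports therefore gives a map $V(0)\to H^*_c(\mathrm{Gr}_J,\mathcal S_V)$, which kills the nontrivial weights of $\check T_X$. Composing with the projection onto $V^{\check T_X}$, we get a graded map, independent of $\chi$:
$$\mathrm{lt}_V:V\longrightarrow H^*_c(\mathrm{Gr}_J,\mathcal S_V).$$
Let $V^X\subset V^*$ be the space of functionals which factor through $\mathrm{lt}_V$. It is graded. By Lemma 3.1 it is stable under $e_L$.

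**Proposition 4.4.** *Let $\nu,\nu'$ be $L$-dominant coweights with $\theta=\nu|_\Xi\in\mathcal C$ and $\nu+\nu'\in\Xi^\perp$. Let $V,V'$ be irreducible with extremal weights $\nu,\nu'$. Let $\chi$ be interior and put $c=\langle\chi,\theta\rangle$.*

*Then some $\xi\in(V\otimes V')^X$ vanishes on $F^{c+1}$ but not on $F^c$. If $\nu=0$, one may take $\xi$ nonzero on the line $V'_{\nu'}$.*

*Proof.* Compose $\mathrm{lt}_{V\otimes V'}$ with restriction to the set $Z$ of (4.2). By (4.1), this kills $F^{c+1}$. We construct a class in $F^c$ with nonzero image.

Put $D=\{g_1\in\overline Y_\nu,\ g_2\in\overline Y_{\nu+\nu'}\}\cap\operatorname{supp}\mathcal S$. The cohomology with supports in its strata $Y_\mu\tilde\times Y_{\mu'}$ is $V_\mu\otimes V'_{\mu'}$, and lies in a single parity. So the generator for the open stratum $D^\circ$, given by $(\mu,\mu')=(\nu,\nu')$, extends to a class $v$ supported on $D$. This class defines an element of $F^c$.

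The intersection $D\cap Z$ is the single point $z=(t^\nu,t^{\nu+\nu'})$. Indeed, let $\mu\ge\nu$ be a weight of $V$ with $\langle\chi,\mu\rangle\le c$. Then $\mu-\nu$ is a sum of positive coroots of $L$. As $\nu$ is extremal and $L$-dominant, $\mu=\nu$. Now $Y_\nu\cap\operatorname{supp}\mathcal S_V=L^+U^-t^\nu$ meets $\mathrm{Gr}_L$ only in $t^\nu$, so (4.1) gives $g_1=t^\nu$. The same argument then determines $g_2$.

We next show that the intersection is transversal. Parametrise the open stratum of $\operatorname{supp}\mathcal S$ by
$$(k,k')\mapsto(kt^\nu,\ kt^\nu k't^{\nu'}),\qquad k,k'\in L^+G,$$
working at a sufficiently high finite jet level. Let $U_\nu$ be the stabiliser of $t^\nu$ in $L^+U^-$.

Near the identity, $k^{-1}x_0$ is in the chart. Write $u^{-1}$ for its $U^-$-coordinate. By Lemma 4.1, $kt^\nu\in Z_\theta$ exactly when $u\in U_\nu$; here we use $\theta\in\mathcal C$. On this locus, near the identity, $k'^{-1}t^{-\nu}k^{-1}x_0$ is again in the chart, with $U^-$-coordinate $u'^{-1}$, say. Then $g_2\in\mathrm{Gr}_J$ exactly when $u'\in U_{\nu'}$.

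Thus $Z$ is cut out by taking, in turn, fibres of maps to $U_\nu\backslash L^+U^-$ and to $U_{\nu'}\backslash L^+U^-$. These maps are equivariant for right multiplication by $L^+U^-$ on $k$ and on $k'$ respectively. So they are smooth, and they remain smooth on the locus $k,k'\in L^+U^-$, which parametrises $D^\circ$.

Hence $Z$ is smooth near $z$, and its cycle class restricts on $D^\circ$ to the class of $z$. The product of the cycle classes of $Z$ and $D^\circ$ is therefore the class of $z$. So $v$ restricts to a generator of the local cohomology of $Z$ at $z$. Corollary 4.3 shows that its image in $H_c^*(Z,\mathcal S)$ is nonzero. ∎

For later use, the case $\nu=0$ also shows the following. If $\mu\in\Xi^\perp$ is $L$-dominant and $\mathrm{Gr}^\mu=L^+G\,t^\mu$, then $\mathrm{Gr}_J\cap\mathrm{Gr}^\mu$ is smooth near $t^\mu$, of dimension $d$, where
$$2d=\langle2\rho,\mu\rangle+\dim\mathrm{Gr}^\mu.\tag{4.3}$$

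## 5. Fusion

### 5.1. Pure classes

The complex $R\Gamma_c(\mathrm{Gr}_J,\mathcal S_V)$ is the fibre of a complex $\mathcal K_V$ on $BL^+J=[L^+G\backslash L^+X]$, defined over $\mathrm{Div}^1$. Put $E_V^k=\mathrm{Ext}^k(\mathcal K_V,\Lambda)$, computed over $\mathrm{Spd}\,C$. We may replace $L^+J$ by a finite jet group [FS, VI.4.1]. There is a spectral sequence
$$H^i(BJ)\otimes H_c^{-j}(\mathrm{Gr}_J,\mathcal S_V)^*\Longrightarrow E_V^{i+j}.$$
As $H^i(BJ)$ is pure of weight $i$, the space $E^k_V$ is finite-dimensional with weights $\ge k$.

For $V$ irreducible and $k$ of the same parity as $V$, let $\mathsf B_V^k\subset E_V^k$ be the part of weight $k$. For other $k$ put $\mathsf B_V^k=0$, and extend additively in $V$. This lowest weight part is $W_F$-stable. Inertia acts on it through a finite quotient, because monodromy lowers weights.

A functional of weight $k$ on $H_c^{-k}$ is killed by all differentials, again by weights. Since $V$ is pure,
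$$V^X=\{a\circ\mathrm{lt}_V:\ a\in\mathsf B_V\}.\tag{5.1}$$

Put $\mathsf B=\bigoplus_{V\text{ irred.}}V\otimes\mathsf B_V$, with its commuting actions of $\check G$ and $W_F$. Each $a\in\mathsf B_V$ gives a $\check G$-map $[a]:V\to\mathsf B$. Define a functional $m$ on $\mathsf B$ by $m\circ[a]=a\circ\mathrm{lt}_V$. By (S1),
$$m(wb)=m\big(2\rho(|w|^{1/2})\,b\big).\tag{5.2}$$

The degree of $a$ has the parity of $V$. So the Koszul signs for exchanging legs cancel against the modified commutativity constraint of [FS, VI.9], and we suppress them.

### 5.2. Colliding two legs

Let $a\in\mathsf B_V^k$ and $b\in\mathsf B^l_{V'}$. The class $a$ is fixed by an open subgroup of inertia, which has $\ell$-cohomological dimension one. So it descends to $\mathrm{Spd}\,\breve F'$ for a finite extension $F'/F$.

Consider the smooth connected curve $S=\mathrm{Spd}\,\breve F'\times\mathrm{Spd}\,C$. Its two projections give two legs, which meet along a discrete set $\Delta$ of $C$-points. Integrating the fusion product over the two-legged Grassmannian of $J$ gives a complex $\mathcal K$ on the two-legged classifying stack over $S$.

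Away from $\Delta$, this complex is $\mathcal K_V\boxtimes\mathcal K_{V'}$. At the diagonal point $s\in\Delta$ it is $\mathcal K_{V\otimes V'}$.

**Proposition 5.1.** *The morphism $a\boxtimes b:\mathcal K\to\Lambda[k+l]$ extends from $S\smallsetminus\Delta$ to $S$. Its value $a*b$ at $s$ is independent of choices and lies in $\mathsf B^{k+l}_{V\otimes V'}$. Moreover*
$$(a*b)\circ\mathrm{lt}_{V\otimes V'}=(a\circ\mathrm{lt}_V)\otimes(b\circ\mathrm{lt}_{V'}).\tag{5.3}$$

*Proof.* At a finite jet level the classifying stack is smooth over $S$. If $i$ is the inclusion of its fibre at $s$, then $i^!\Lambda=\Lambda(-1)[-2]$. So the obstruction at $s$ is a residue
$$\mathrm{Res}(a,b)\in E^{k+l-1}_{V\otimes V'}(-1).$$

Modulo $\ell^n$, the residue depends only on the étale germ of $a$ at $s$. Since $\mathcal K_V$ is dualisable, this germ is determined by its value at $s$. Thus $\mathrm{Res}$ is a canonical pairing attached to the diagonal point of $\mathrm{Div}^1\times\mathrm{Spd}\,C$. The group $W_F$ acts on this curve and fixes that point, so $\mathrm{Res}$ is $W_F$-equivariant.

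Now $a\otimes b$ has weight $k+l$, while the target has weights $\ge k+l+1$. So the residue vanishes. The obstructions at the other points of $\Delta$ have the form $\mathrm{Res}(wa,b)$ and vanish too. Integrally they all lie in one finitely generated $\Lambda$-module, so a single power of $\ell$ kills them. This gives the extension.

The difference of two extensions, restricted to $s$, factors through $i^!\Lambda\to\Lambda$. That map is zero, being pulled back from a class in $H^2(\mathrm{Spd}\,C)$. Hence $a*b$ is also a canonical equivariant pairing, and it has weight $k+l$.

Finally, the construction of $\mathrm{lt}$ works over $S$ by (S3). Composing it with the extension gives a morphism of local systems on $S$. This morphism is the right side of (5.3) away from $\Delta$, and the left side at $s$. ∎

### 5.3. The algebra

Let $\mathsf A$ be the quotient of $\mathrm{Sym}\,\mathsf B$ by the relations
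$$[a](v)\,[b](v')=[a*b](v\otimes v'),\qquad 1_{H^0(BJ)}=1,\qquad H^{>0}(BJ)=0.\tag{5.4}$$
It carries commuting actions of $\check G$ and $W_F$. By (5.3), $m$ defines an algebra homomorphism $\mathsf A\to\overline{\mathbb Q}_\ell$. The map $\mathsf B\to\mathsf A$ is surjective, so $\mathsf A^{\check G}=\overline{\mathbb Q}_\ell$.

## 6. The closed orbit

Let $\check K\subset\check G$ be the stabiliser of $m$. The algebra $\mathsf A$ is a union of finitely generated $\check G\times W_F$-stable subalgebras $\mathsf A'$. We always take $\mathsf A'$ sufficiently large. Then $\check K$ is also the stabiliser of $m\in\mathrm{Spec}\,\mathsf A'$.

**Proposition 6.1.**

1. *The orbit $\check Gm$ is the unique closed orbit in $\mathrm{Spec}\,\mathsf A'$.*
2. *The group $\check K$ is reductive, and $V^X=(V^*)^{\check K}$ for all $V$.*
3. *One has $\check K\cap\check L=\check T_X$, and $\check K$ centralises $h$ and $e_L$.*

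*Proof.* By construction $\check T_X$ fixes $m$. Let $\mu\in\Xi^\perp$ be $L$-dominant. In the irreducible representation of extremal weight $\mu$, the extremal vector generates an irreducible $\check L$-module $E_\mu$.

By Proposition 4.4, a homogeneous leading term restricts on $E_\mu$ to the highest weight coordinate $\xi^+_\mu$. Composing with a power of $e_L$ gives the lowest weight coordinate $\xi_\mu^-$.

Let $\mu$ run through a finite generating set of the monoid of such coweights, stable under duality $\mu\mapsto\mu^*$ for $\check L$. We obtain an $\check L$-equivariant map
$$\mathrm{Spec}\,\mathsf A'\to\prod_\mu(E_\mu^*)^2,\qquad m\mapsto(\xi_\mu^+,\xi_\mu^-)_\mu .$$
The image point has stabiliser $\check T_X$, so $\check K\cap\check L=\check T_X$.

At any point in the closure of its orbit, the $+$ entries are eigenvectors for one Borel subgroup of $\check L$, and the $-$ entries for another. The invariant pairings $\langle\xi^+_\mu,\xi^-_{\mu^*}\rangle$ are nonzero. So all entries are nonzero, the two Borel subgroups are opposite, and the stabiliser is again $\check T_X$. Hence this orbit is closed, and so is $\check Lm$.

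Since $\check L=Z_{\check G}(\check T_X)$, Luna's criterion [Lu] shows that $\check Gm$ is closed. It is the only closed orbit, because all invariants are constant. Part 2 follows from Matsushima's theorem, from (5.1), and from the surjectivity of $\mathsf B\to\mathcal O(\check G/\check K)$.

The spaces $V^X$ are stable under $2\rho$ and $e_L$, so both normalise $\check K$. By (2.1), so does $h$. For an invariant trace form, $h$ is orthogonal to $\check{\mathfrak k}^{\check T_X}=\check{\mathfrak t}_X$, hence to $\check{\mathfrak k}$. For $g\in\check K$ we get
$$\mathrm{Ad}(g)h-h\in\check{\mathfrak k}\cap\check{\mathfrak k}^\perp=0 .$$
Then $\mathr m{Ad}(g)e_L-e_L$ is an element of $\check{\mathfrak k}$ of $h$-weight $2$, so it vanishes as well. ∎

In particular, $\check T_X$ is a self-centralising maximal torus of $\check K$.

## 7. Identification with the dual group

**Theorem 7.1.** *The group $\check K$ is $\check T$-conjugate to $\check G_X$.*

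We first find the simple root subgroups inside $\check K$ by degeneration. Proposition 4.4 will then show that they generate it.

### 7.1. Degeneration

**Lemma 7.2.** *For $\sigma\in\Sigma$, one has $\check K(X_\sigma)\subset\check K(X)$.*

*Proof.* Restrict the family of §2.3 to $z\in\{0\}\cup\{p^r:r\ge0\}\subset\mathcal O$. We get a locally closed family of Grassmannians $\mathrm{Gr}_{J_z}$ over this profinite set, and $\mathrm{lt}_V$ is defined in the family. For $z\ne0$, the fibre is a $T$-translate of $\mathrm{Gr}_J$.

Suppose that the leading term of an integral vector $v$ vanishes at $z=0$. By base change, it vanishes modulo $\ell^n$ at all nearby $z$. As $n$ is arbitrary, it vanishes for $X$. Thus $V^X\subset V^{X_\sigma}$ for all $V$. Now apply Proposition 6.1(2). ∎

Adjoining a torus of automorphisms to $G$ does not change $V^X$ for $V\in\mathrm{Rep}\,\check G$. So the old $\check K$ is the projection of the new one, and we may study $X_\sigma$ under the assumption (2.2).

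### 7.2. One spherical root

Assume (2.2), and let $\alpha,\mu_0,M$ be as in Lemma 2.1. Put $\mu=n\mu_0$, and let $V$ be irreducible with extremal weight $\mu+2\alpha^\vee$. For $n\gg0$, the weights of $V$ maximising $(\mu_0,\cdot)$ are the $\mu+i\alpha^\vee$ with $|i|\le2$. They span an irreducible $\check M$-module, which we call the *face* of $V$.

**Lemma 7.3.** *For $n\gg0$, the map $\mathrm{lt}_V$ vanishes on $V_\mu$.*

*Proof.* The cocharacter $\mu_0$ retracts an open subset of $\operatorname{supp}\mathcal S_V$ onto the fixed component $t^\mu\,\mathrm{Gr}_{\mathrm{SL}_2(\alpha)}^{\le2\alpha^\vee}$. The retraction moves each point within its $L^+G$-orbit. It preserves $Z_0$, which is closed and $T_0$-stable.

The point $t^\mu$ is isolated in the intersection of $Z_0$ with this fixed component. Indeed, near $t^\mu$ the intersection is a translate of the Grassmannian of $J\cap\mathrm{SL}_2(\alpha)$, which is discrete by Lemma 2.1. Consequently, near $t^\mu$, the set $\mathrm{Gr}_J\cap\operatorname{supp}\mathcal S_V$ lies in $\mathrm{Gr}^\mu$. So it is smooth there, of the dimension $d$ given by (4.3).

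By (4.1), a point of $\overline Y_\mu\cap\mathrm{Gr}_J$ lies in an orbit $L^+L\,t^{\mu'}$, where $\mu'-\mu$ is a sum of positive coroots of $L$. Since $\mu_0$ is strictly $L$-dominant, such a point is in $\operatorname{supp}\mathcal S_V$ only if $\mu'=\mu$. It is then $t^\mu$.

Thus $\mathrm{lt}_V(V_\mu)$ comes from local cohomology at $t^\mu$. This is the stalk of $\mathcal S_V$ in degree $\langle2\rho,\mu\rangle-2d=-\dim\mathrm{Gr}^\mu$. The stalk vanishes, because $\mathcal S_V$ is the intersection complex of a strictly larger orbit. ∎

**Proposition 7.4.** *Under (2.2), $\check K$ contains a subgroup of type $A_1$ attached to $\sigma$ as in §2.2.*

*Proof.* Let $\check G/\check Q$ be the orbit of the extremal line of weight $\mu_0$, so that $\check M$ is a Levi subgroup of $\check Q$. Proposition 4.4 gives a $\check K$-invariant section $\xi_0$ of the corresponding ample line bundle, nonzero at the base point.

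The stabiliser $\check K_0=\check K\cap\check Q$ contains a maximal torus of $\check K$. Hence the $\check K$-orbit of the base point is closed in the affine variety $\{\xi_0\ne0\}$, and $\check K_0$ is reductive.

Suppose that $\check K_0^\circ=\check T_X$. Then $\check K_0$ normalises $Z_{\check G}(\check T_X,h)=\check T$, so it lies in $N_{\check M}(\check T)$. It fixes the line of weight $\mu_0$, since $\xi_0$ is invariant. The face of $V$ is $\mathrm{Sym}^4\otimes\mu_0^n$, and the normaliser of the torus in $\mathrm{SL}_2$ fixes the zero weight line of $\mathrm{Sym}^4$. So the middle weight functional on the face is $\check K_0$-invariant.

By Borel–Weil, $V^*$ is the space of sections of the homogeneous bundle whose fibre is the dual of the face. Our functional gives an invariant section on the closed orbit. By reductivity, it extends to an invariant section on $\{\xi_0\neq0\}$. After multiplying by a power of $\xi_0$, which increases $n$, it extends to $\check G/\check Q$. We obtain an element of $V^X$ which is nonzero on $V_\mu$. This contradicts Lemma 7.3.

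So $\check K_0^\circ$ has a root. The reductive group $\check K_0^\circ\cdot h(\mathbb G_m)\subset\check Q$ contains a torus with centraliser $\check T$, so it lies in $\check M$. Its coroot lies in $\Xi_{\mathbb Q}$ and in the span of the roots of $M$, and is therefore proportional to $\sigma$. The derived group of $\check M$ has type $A_1$ or $A_1\times A_1$, and the assertion follows. ∎

### 7.3. Proof of Theorem 7.1

By Lemma 7.2 and Proposition 7.4, $\check K^\circ$ contains a $\check T$-conjugate of $\check G_X$. In particular, the Weyl group of $\check K^\circ$ contains $W_X$.

Put $W'=N_{\check K}(\check T_X)/\check T_X$. This group acts faithfully on $\check T_X$. We claim that
$$\langle\chi,y\theta\rangle\le\langle\chi,\theta\rangle\qquad(y\in W',\ \theta\in\mathcal C,\ \chi\in\Xi^+).\tag{7.1}$$

After scaling, $\theta$ is the restriction of an $L$-dominant coweight $\nu$. Let $\nu'$ be the $L$-dominant conjugate of $-\nu$, and let $V,V'$ be as in Proposition 4.4. By continuity we may assume that $\chi$ is interior and separates the weights of $\check T_X$ on $V$ and $V'$.

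The functional $\xi$ of Proposition 4.4 is then nonzero on $V_\theta\otimes V'_{-\theta}$, where the subscripts denote weights of $\check T_X$. It is $\check K$-invariant, so it is also nonzero on $V_{y\theta}\otimes V'_{-y\theta}$. Since it vanishes on $F^{c+1}$, we get (7.1).

Now let $y\in W'$, and let $\theta\in\mathcal C$ be generic. Choose $y'\in W_X$ with $y'y\theta\in\mathcal C$. Applying (7.1) in both directions gives $y'y\theta=\theta$, so $y'y=1$.

Hence $W'=W_X$, and every element of $W'$ is represented in $\check K^\circ$. So $\check K$ is connected. It has the same rank and the same number of roots as its subgroup conjugate to $\check G_X$, so the two are equal. ∎

## 8. The period sheaf

### 8.1. Cohomological correspondences

Let $\mathrm{Bun}_G^X$ classify $G$-bundles on the Fargues–Fontaine curve together with a section of the associated $X$-bundle. The map $p:\mathrm{Bun}^X_G\to\mathrm{Bun}_G$ is compactifiable and representable in locally spatial diamonds [FS, IV.4.2]. The period sheaf is $\mathcal P=p_!\Lambda$.

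As $X$ is quasi-affine, the fibre of $p$ over the trivial bundle is $X(F)$ (see also [TL]). Restriction to the diagonal gives a morphism
$$\mathrm{can}:p^*\mathcal P\to\Lambda .$$
On the trivial locus, modulo $\ell^n$, its adjoint induces the inclusion $C_c^\infty(X(F))\to C^\infty(X(F))$.

Let $T_V$ be the Hecke functors. By [FS, IX.2], the pullback of $T_{V_1\boxtimes\cdots\boxtimes V_r}\mathcal P$ to $\mathrm{Bun}_G\times(\mathrm{Spd}\,C)^r$ is constant with value $T_{V_1\otimes\cdots\otimes V_r}\mathcal P$. It carries an action of $W_F^r$.

We shall repeatedly use the following fact [Sc, Theorem 19.5]. Pullback along $\mathrm{Spd}\,C'\to\mathrm{Spd}\,\overline{\mathbb F}_q$ is fully faithful over any small v-stack, for $C'$ algebraically closed. So a morphism between such constant complexes has the same value at every geometric point.

By base change, $p^*T_{V_1\boxtimes\cdots\boxtimes V_r}\mathcal P$ is computed by integrating over a modified bundle together with a second section. The condition that the two sections agree away from the legs is closed. By Beauville–Laszlo gluing, this closed locus is a twisted form of the Grassmannian of $J$. Restricting to it gives a map to the pullback of the local complex $\mathcal K$.

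Let $x=(x_1,\dots,x_r)$ be a geometric point of $(\mathrm{Spd}\,C)^r$ whose legs are distinct in $\mathrm{Div}^1$. Classes $a_j\in\mathsf B_{V_j}$ then give
$$\Psi_x(a_1,\dots,a_r)\in\mathrm{Ext}^*(p^*T_{V_1\otimes\cdots\otimes V_r}\mathcal P,\Lambda).$$

**Proposition 8.1.** *The element $\Psi=\Psi_x$ is independent of $x$, and symmetric in the legs. Moreover*
$$\Psi(a_1,a_2,a_3,\dots)=\Psi(a_1*a_2,a_3,\dots),\tag{8.1}$$
$$\Psi(wa_1,a_2,\dots)\circ(w,1,\dots,1)=\Psi(a_1,a_2,\dots).\tag{8.2}$$

*Proof.* Fix $x_2,\dots,x_r$ over $C'$, and let the first leg vary over $\mathrm{Spd}\,\breve F'\times\mathrm{Spd}\,C'$. Proposition 5.1 extends the morphism across the collisions with each $x_j$. These extensions are defined on open sets whose pairwise intersections are the locus of distinct legs. They therefore glue by Mayer–Vietoris.

Pull the result back to $\mathrm{Spd}\,C\times\mathrm{Spd}\,C'$. By full faithfulness it has the same value at every point. This gives independence of $x_1$, and evaluation at $x_1=x_2$ gives (8.1).

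Any two configurations are joined by moving one leg at a time, so $\Psi$ is independent of $x$, and hence symmetric. Finally, transport of structure identifies the left side of (8.2) with $\Psi_{x'}(a_1,a_2,\dots)$, where $x'$ is obtained by acting with $w$ on $x_1$. ∎

### 8.2. Excursion operators

Fix $w_1,\dots,w_n\in W_F$. An invariant function $f\in\mathcal O(\check G^n)^{\check G}$ defines an excursion operator $S_f$. It acts on an irreducible $\pi$ by the scalar $f(\varphi_\pi(w_1),\dots,\varphi_\pi(w_n))$ [FS, IX.4].

**Theorem 8.2.** *Suppose that $f$ vanishes on $\prod_i\check K\cdot2\rho(|w_i|^{-1/2})$. Then $S_f$ is nilpotent on $C_c^\infty(X(F))$, taken with the unnormalised action.*

*Proof.* Put
$$\mathsf M=\bigoplus_{V\text{ irred.}}V\otimes\mathrm{Ext}^*(p^*T_V\mathcal P,\Lambda).$$
The morphisms $\Psi$ define a $\check G$-map $\mathrm{Sym}\,\mathsf B\to\mathsf M$ sending $1$ to $\mathrm{can}$.

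This map factors through $\mathsf A$. The first relation in (5.4) is (8.1), and the second is clear. For the third, apply (8.2) to a leg with trivial representation, and note that $\mathrm{Fr}-1$ is invertible on $H^{>0}(BJ)$.

We recall Drinfeld's construction [LZ]. For $U\in\mathrm{Rep}\,\check G$, let the matrix coefficients of $U$ in the variable $g_i$ act on $\mathsf M$ by precomposition with
$$T_{U^*\otimes U}\xrightarrow{\ (1,w_i)\ }T_{U^*\otimes U}\xrightarrow{\ \mathrm{ev}\ }\mathrm{id}.$$
Since Hecke functors are functorial in the set of legs, this makes $\mathsf M$ an equivariant $\mathcal O(\check G^n)$-module. Invariant functions act on $\mathrm{can}$ through the excursion operators. By the duality identity for $U$, the action of $w_i$ on a leg labelled by $U$ becomes the action of the universal element $g_i$ on $U$.

Hence (8.2) says that the $\mathcal O(\check G^n)$-linear extension
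$$\mathcal O(\check G^n)\otimes\mathsf A'\longrightarrow\mathsf M$$
kills the ideal generated by the elements $g_iw_ib-b$, for $b\in\mathsf A'$. The zero set of this ideal is
$$\mathrm{Fix}=\{(g_1,\dots,g_n,y)\in\check G^n\times\mathrm{Spec}\,\mathsf A':\ g_iw_iy=y\text{ for all }i\}.$$

We claim that $f$ vanishes on $\mathrm{Fix}$. Suppose first that $y\in\check Gm$. After conjugating we may take $y=m$, and then the claim follows from (5.2).

Otherwise, let $\check P$ be Kempf's optimal parabolic subgroup for $y$ relative to the unique closed orbit [Ke]. Each $w_i$ commutes with $\check G$ and preserves that orbit, so $y$ and $w_iy$ have the same optimal parabolic. Thus $g_i$ normalises $\check P$, and so lies in it. The limit of $(g_1,\dots,g_n,y)$ under an optimal cocharacter therefore exists in $\mathrm{Fix}$. It lies over the closed orbit, and $f$ takes the same value there. This proves the claim.

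By the Nullstellensatz, $\mathrm{can}\circ p^*S_f^N=0$ for some $N$. Multiply $f$ by a power of $\ell$ so that this holds integrally. Restrict to the trivial locus and reduce modulo each power of $\ell$. As $\mathrm{can}$ is injective there, $S_f^N$ kills $C_c^\infty(X(F))$. ∎

### 8.3. Proof of Theorem 1.1

Return to a general $X$. The points of the open orbit are dense in $X(F)$, so restriction of functions to it is injective. These points form finitely many $G(F)$-orbits, and we may treat each separately. Replacing a stabiliser by its identity component enlarges the function space, and changes neither $\check G_X$ nor $\iota$. So we may assume that $X$ is as in Section 2.

By Theorem 8.2, the element $S_f^N$ of the Bernstein centre kills $C_c^\infty(X(F))$. On vectors of a fixed level it acts by a compactly supported distribution. It therefore kills all smooth vectors in $C^\infty(X(F))$ as well. So
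$$f(\varphi_\pi(w_1),\dots,\varphi_\pi(w_n))=0$$
for every subquotient $\pi$ of the unnormalised representation, and for every $f$ as in that theorem.

A semisimple parameter is finite on inertia. We can therefore choose $w_1,\dots,w_n$ whose images generate the image of $(\varphi_\pi,|\cdot|^{-1/2})$ in $\check G\times\mathbb G_m$. The Zariski closure of this image is reductive, so the corresponding tuple has a closed conjugacy class [Ri].

Let $\check K'\subset\check G\times\mathbb G_m$ be the reductive group of all $(k\cdot2\rho(z),z)$ with $k\in\check K$. The map
$$\check K'^{\,n}/\!\!/\check K'\longrightarrow(\check G\times\mathbb G_m)^n/\!\!/\check G$$
is finite [Vi]. Hence its image is closed, and contains the class of our tuple. A preimage with closed $\check K'$-orbit generates a subgroup with reductive closure, so it also has closed $\check G$-orbit [Ri]. It is therefore conjugate to our tuple. Thus, after conjugation,
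$$\varphi_\pi(w)\in\check K\cdot2\rho(|w|^{-1/2})\quad\text{for all }w.$$

Now use (2.1), and twist to the normalised action. This gives
$$\varphi_\pi(w)\in\check K\cdot h(|w|^{-1/2})\,\eta(|w|^{\kappa}),$$
where $\kappa\in\{0,\pm1\}$ depends only on sign conventions. To determine $\kappa$, take $\mathrm{GL}_2$ acting on $\mathbb A^2\smallsetminus0$. There the parameters are of the form $\chi\oplus1$, by compatibility with parabolic induction [FS, I.9.6]. This forces $\kappa=0$.

Conjugating by the Weyl element of the $\mathfrak{sl}_2$-triple through $e_L$ and $h$ reverses the sign of $h$ and centralises $\check K$. Theorem 7.1 now gives (1.1).

The central elements used above, twisted by the normalisation, also kill $L^2(X(F))$. So they vanish on its support, and the same argument applies there. If $\varphi_\pi$ is not of the form (1.1), one of them is zero on $C_c^\infty(X(F))$ and invertible on $\pi$. This kills all the Ext groups. ∎

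## 9. Generalised Whittaker models

### 9.1. The twisted case

Let $\gamma$ be an $\mathfrak{sl}_2$-triple in $\mathfrak g$. Following [GW, §2], it determines a parabolic subgroup $L_\gamma U$, a subgroup $U^+\subset U$, and a homomorphism $U^+\to\mathbb G_a$ which defines the character $\chi_\gamma$.

Let $H$ be a reductive subgroup centralising $\gamma$, and let $S^+$ be a representation of $H$. Put
$$X=G\times^{HU^+}S^+,\qquad W=\mathrm{ind}_{HU^+}^G\big(\chi_\gamma\otimes C_c^\infty(S^+)\big).$$
Assume that $X$ is spherical and has an eigen volume form, and normalise $W$ accordingly. The quantization of a polarised hyperspherical variety has this form, up to replacing $H$ by its pure inner forms [BZSV, §3].

The homomorphism $U^+\to\mathbb G_a$ defines a $\mathbb G_a$-torsor $\widetilde X\to X$. The diagonal torus of $\gamma$ acts on $\widetilde X$ by $G$-automorphisms, and scales the structure group nontrivially. Since $B$ has an open orbit on $X$, it follows that $B\times\mathbb G_m$ has an open orbit on $\widetilde X$.

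The variety $\widetilde X$ is smooth. It is also quasi-affine, because $H^\circ$ lies in the kernel of the strictly dominant character $\det(\mathrm{Ad}|_{\mathfrak u})$ of $L_\gamma$.

Let $(\check G_W,\iota)$ be the projection to $\check G$ of the dual data of the $G\times\mathbb G_m$-variety $\widetilde X$. These are the dual data of the Whittaker-induced variety in the sense of [SV, §2.6]. The torus and $\iota$ are those of $X$, and the spherical roots are those of $\widetilde X$.

**Theorem 9.1.** *The parameter of every irreducible subquotient of $W$ has the form (1.1), with $\phi$ valued in $\check G_W$.*

*Proof.* Apply Theorem 8.2 to the open orbit of $G\times\mathbb G_m$ on $\widetilde X$, with $f$ pulled back from $\check G^n$. By compatibility with products [FS, IX.6.2], the resulting operator is the excursion operator $S_f$ for $G$. A power of it therefore kills all $G(F)$-smooth functions on $\widetilde X(F)$. Up to the normalising twist, these functions contain $W$. Conclude as in §8.3. ∎

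This proves Theorem 1.2.

### 9.2. Examples

The table lists some cases, ignoring isogenies as in [GW, §9]. A pair $(\gamma,H)$ denotes the generalised Whittaker model with $S^+=0$. For even $\gamma$, its spherical roots are those of $L_\gamma/H$ together with the simple roots outside $L_\gamma$. The last two columns are read off from §2.2.

| $G$ | Model | Dual group | Type of $\iota$ |
|---|---|---|---|
| $\mathrm{PGSp}_6$ | $([3,3],\ A_1)$ | $G_2$ | trivial |
| $\mathrm{PGSp}_8$ | $([3,3,1,1],\ A_1\times A_1)$ | $\mathrm{Spin}_7$ | trivial |
| $\mathrm{Spin}_8$ | $G/G_2$ | $A_1^3$ | $[2,2,1^4]$ |
| $\mathrm{Spin}_9$ | $G/\mathrm{Spin}_7$ | $A_1^2$ | $[3,3,1,1]$ |
| $\mathrm{Spin}_{10}$ | $G/\mathrm{Spin}_7$ | $A_1\times A_3$ | $[2,2,1^6]$ |
| $F_4$ | $(\tilde A_2,\ G_2)$ | $G_2$ | $\tilde A_2$ |
| $E_6$ | $(D_4,\ A_2)$ | $F_4$ | trivial |
| $E_6$ | $(2A_2,\ G_2)$ | $A_5$ | $A_1$ |
| $E_7$ | $((3A_1)'',\ F_4)$ | $C_3$ | $D_4$ |
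| $E_7$ | $(D_4,\ C_3)$ | $F_4$ | $(3A_1)''$ |
| $E_7$ | $(A_5'',\ G_2)$ | $D_6$ | $A_1$ |
| $E_8$ | $(D_4,\ F_4)$ | $F_4$ | $D_4$ |
| $E_8$ | $(E_6,\ G_2)$ | $E_7$ | $A_1$ |

For $\mathrm{Spin}_{10}/\mathrm{Spin}_7$ one first adjoins the torus centralising $\mathrm{Spin}_7$, and projects as in Theorem 9.1.

The rows for $\mathrm{PGSp}_8$ and $\mathrm{Spin}_9$ are the two branching problems of a dual pair predicted in [GW, §9]. The variety $\mathrm{Spin}_9/\mathrm{Spin}_7$ is not wavefront. At the level of semisimple parameters, both directions of that prediction now hold.
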